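\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\I}{\mathbb I}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vc}{\mathbf c}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\dimH}{\dim_{\rm H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thmL}{Theorem LLVWZ}
\newtheorem*{thmHa}{Theorem H1}
\newtheorem*{thmHb}{Theorem H2}
\newtheorem*{thmK}{Theorem KMY}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Diophantine approximation and the Mass Transference Principle: dispensing with monotonicity and full measure}
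\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We strengthen the two main theorems of Li, Liao, Velani, Wang \& Zorin (Adv.\ Math.\ 2025). We remove the full measure hypothesis from their Mass Transference Principle for rectangles. The enlarged rectangles need only form a $\limsup$ set that is large for $t$-dimensional Hausdorff content, and for every $t$ we find the exact condition on the side lengths under which transference takes place. We also remove monotonicity from their theorem on weighted simultaneous approximation, and pass from dimension to measure. For arbitrary approximating functions and an arbitrary dimension function $f$, an explicit series decides whether the Hausdorff $f$-measure of the approximable set is zero or full. The Lebesgue case is the weighted analogue of Catlin's conjecture.
\end{abstract}

\section{Introduction}

Let $\Psi=(\psi_1,\dots,\psi_d)$ be a $d$-tuple of positive functions on $\N$. The central object of weighted simultaneous approximation is the set
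\[
W_d(\Psi):=\big\{\mathbf x\in\I^d:\ \|qx_i\|\le\psi_i(q)\ \ (1\le i\le d)\ \text{ for infinitely many } q\in\N\big\},
\]
where $\I=[0,1]$ and $\|x\|=\operatorname{dist}(x,\Z)$. Since $\|x\|\le1/2$, we may and do assume that $\psi_i\le 1/2$. We put
\[
\ell_i(q):=\psi_i(q)/q ,
\]
so that $W_d(\Psi)$ is a $\limsup$ set of rectangles with rational centres and radii $\ell_1(q),\dots,\ell_d(q)$.

Rynne \cite{Ry} found the Hausdorff dimension of $W_d(\Psi)$ for power functions. Wang \& Wu \cite{WW} treated non-increasing functions of at most polynomial decay. Li, Liao, Velani, Wang \& Zorin \cite[Theorem 1.1]{LLVWZ} removed the condition on the decay. Let $\mathcal U(\Psi)\subset[0,\infty]^d$ be the set of accumulation points of $(-\log\psi_i(q)/\log q)_{1\le i\le d}$, and write $x^+=\max\{x,0\}$.

\begin{thmL}
If every $\psi_i$ is non-increasing, then
\[
\dimH W_d(\Psi)=\sup_{\mathbf t\in\mathcal U(\Psi)}\min\Big\{\min_{i:\,t_i<\infty}\frac{d+1+\sum_k(t_i-t_k)^+}{1+t_i},\ \#\{i:t_i<\infty\}\Big\}.
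\]
\end{thmL}

He \cite[Theorem 1.6]{He2} has since refined this to a statement about measure. A \emph{dimension function} is a continuous non-decreasing function $f:(0,\infty)\to(0,\infty)$ with $f(r)\to0$ as $r\to0$. We call it \emph{$d$-admissible} if $r^{-d}f(r)$ is non-increasing and $f(1)=1$. This is only a normalisation; see Remark~\ref{rem:norm}. For such $f$, let
\begin{equation}\label{kappa}
\kappa_f(q):=\min_{r>0}\ f(r)\prod_{i=1}^d\max\Big\{1,\frac{\ell_i(q)}{r}\Big\}.
\end{equation}
Up to a constant, this is the least cost of covering one of our rectangles by equal cubes. We write $\kappa_s$ when $f(r)=r^s$.

\begin{thmHa}
Let every $\psi_i$ be non-increasing. Suppose that $r^{-d}f(r)\to\infty$ as $r\to0$ and that, for some integer $0\le k<d$, the function $r^{-k}f(r)$ is non-decreasing and $r^{-k-1}f(r)$ is non-increasing. Then
\begin{equation}\label{simple}
\cH^f(W_d(\Psi))=\begin{cases}0&\text{if }\ \sum_q q^d\kappa_f(q)<\infty,\\ \cH^f(\I^d)&\text{if }\ \sum_q q^d\kappa_f(q)=\infty.\end{cases}
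\end{equation}
\end{thmHa}

Both theorems are false without monotonicity. For $d=1$, Duffin \& Schaeffer \cite{DS} showed that the natural volume sum does not determine the Lebesgue measure of $W_1(\psi)$. The correct series was conjectured by Catlin \cite{Cat} and established by Koukoulopoulos \& Maynard \cite{KM}. For $d\ge2$ and $\psi_1=\dots=\psi_d$, Gallagher \cite{Ga} showed that monotonicity is not needed. For unequal functions it is needed again, as one sees by taking $\psi_2=\dots=\psi_d=1/2$; compare \cite[Theorem 2]{HR}. As far as we know, no criterion for general $\Psi$ has been available, even for Lebesgue measure in the plane. Our first theorem provides one. Its statement requires two definitions.

\medskip
\noindent\emph{The series.} For $Q\subset\N$, $n\in\N$ and $\eta\ge0$, let
\[
Q_j(n,\eta):=\{q\in Q:\ n\mid q,\ \ell_j(q)>\eta\}.
\]
Put $\Sigma_{d+1}(Q):=1$ if $Q\ne\emptyset$, and $\Sigma_{d+1}(\emptyset):=0$. For $j=d,d-1,\dots,1$ in turn, put
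\begin{equation}\label{series}
\Sigma_j(Q):=\sum_{n=1}^\infty\varphi(n)\int_0^\infty\min\big\{1,\ \Sigma_{j+1}\big(Q_j(n,\eta)\big)\big\}\,d\eta ,
\end{equation}
where $\varphi$ is Euler's function. Finally, let $\Sigma(\Psi)$ be the sum of the $d!$ quantities
\[
\Sigma_1\big(\{q:\psi_1(q)\le\dots\le\psi_d(q)\}\big)
\]
obtained by relabelling the functions in all possible ways.

\medskip
\noindent\emph{The enlarged functions.} Since $f(r)\ge r^d$ for $r\le1$, we have $\kappa_f(q)\ge\prod_i\ell_i(q)$. So there is a unique $\rho_q\in[\min_i\ell_i(q),1/(2q)]$ with
\begin{equation}\label{rho}
\prod_{i=1}^d\max\{\ell_i(q),\rho_q\}=\min\{\kappa_f(q),(2q)^{-d}\}.
\end{equation}
Let $\Psi^f$ be the $d$-tuple with components $\psi_i^f(q):=\max\{\psi_i(q),q\rho_q\}$. In other words, we lengthen the shortest sides of each rectangle until its volume matches its covering cost. Note that $\Psi^f=\Psi$ when $f(r)=r^d$.

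\begin{theorem}\label{thm:main}
Let $\psi_1,\dots,\psi_d:\N\to(0,1/2]$ be arbitrary functions. Then $W_d(\Psi)$ has Lebesgue measure $0$ if $\Sigma(\Psi)<\infty$, and Lebesgue measure $1$ otherwise. More generally, for every $d$-admissible $f$,
\[
\cH^f(W_d(\Psi))=\begin{cases}0&\text{if }\ \Sigma(\Psi^f)<\infty,\\ \cH^f(\I^d)&\text{if }\ \Sigma(\Psi^f)=\infty.\end{cases}
\]
\end{theorem}

\begin{remark}
For $d=1$, $\Sigma(\Psi)$ is Catlin's series $\sum_n\varphi(n)\max_{q:\,n\mid q}\psi(q)/q$. For $d=2$,
\[
\Sigma_1(Q)=\sum_{n}\varphi(n)\int_0^\infty\min\Big\{1,\ \sum_k\varphi(k)\max\{\ell_2(q):q\in Q,\ n\mid q,\ k\mid q,\ \ell_1(q)>\eta\}\Big\}\,d\eta,
\]
with $\max\emptyset=0$. The theorem also shows that mass transference is reversible for these sets: $W_d(\Psi)$ is $\cH^f$-null if \emph{and only if} $W_d(\Psi^f)$ is Lebesgue null.
\end{remark}

\begin{remark}\label{rem:norm}
For any dimension function $f$, let $f_*(r):=\inf_{0<\lambda\le1}\lambda^{-d}f(\lambda r)$. Subdividing cubes shows that $\cH^f$ and $\cH^{f_*}$ are comparable on $\R^d$. Either $f_*\equiv0$, or $f_*/f_*(1)$ is $d$-admissible. Thus Theorem~\ref{thm:main} covers all dimension functions.
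\end{remark}

The first consequence is a version of Theorem~LLVWZ with no hypothesis on $\Psi$. For $d=1$ it is due to Hinokuma \& Shiga \cite{HS}, and for power functions along a set of denominators to Rynne \cite{Ry}.

\begin{corollary}\label{cor:dim}
For arbitrary $\Psi$, and with the convention $\inf\emptyset=d$,
\[
\dimH W_d(\Psi)=\inf\Big\{0<s\le d:\ \sum_q q^d\kappa_s(q)<\infty\Big\}.
\]
\end{corollary}

The second consequence extends Theorem~H1 to all $f$, and determines exactly when its monotonicity hypothesis can be dropped.

\begin{corollary}\label{cor:simple}
Let $f$ be $d$-admissible.
\begin{itemize}
\item[(i)] The law \eqref{simple} holds whenever every $\psi_i$ is non-increasing.
\item[(ii)] The law \eqref{simple} holds for all $\Psi$ if and only if $\liminf_{r\to0}f(r)/r^{d-1}>0$.
\end{itemize}
\end{corollary}

For a concrete example, let $\tau>0$ and let $Q\subset\N$ be any infinite set. Let $S_Q(\tau)$ consist of the points of $\I^2$ with
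\[
\|qx_1\|\le q^{-\tau}\qquad\text{and}\qquad\|qx_2\|\le e^{-q}
\]
for infinitely many $q\in Q$. The case $Q=\N$ is the motivating example of \cite{LLVWZ}. Setting $\psi_1(q)=\psi_2(q)=e^{-q}$ for $q\notin Q$ adds only a set of dimension zero. Hence, for $0<s\le1$, the measure $\cH^s(S_Q(\tau))$ is zero or infinite according as $\sum_{q\in Q}q^{2-s(1+\tau)}$ converges or diverges.

Theorem~LLVWZ was derived from a Mass Transference Principle for rectangles, which is the main result of \cite{LLVWZ}. That principle starts from a $\limsup$ set of enlarged rectangles that has full measure. In \S\ref{sec:mtp} we allow this set to be null, and ask only that it be uniformly $t$-dimensional in the sense of Hausdorff content. Theorem~\ref{thm:mtp} gives a necessary and sufficient condition on the side lengths for transference from such a set. Theorem~\ref{thm:dim} gives the best possible dimension bound for every $t$. At the largest value of $t$ it contains \cite[Theorem 2.1]{LLVWZ}.

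\begin{remark}
The deep arithmetic input is a variance estimate of Koukoulopoulos, Maynard \& Yang \cite{KMY}, which we use as a black box. Integrating out coordinates, so that intervals around reduced fractions become bump functions, is a device used by Fr\"uhwirth \& Hauke \cite{FH} in the multiplicative problem. That $W_d(\Psi)$ is best approached through transference from balls was observed by He \cite{He2}, and Proposition~\ref{prop:lower} below could also be deduced from \cite{KR,Zh}. The use of Hausdorff content in mass transference follows Eriksson-Bique \cite{EB} and He \cite{He1}.
\end{remark}

\section{Mass Transference Principles}\label{sec:mtp}

For $1\le i\le p$, let $X_i$ be a compact metric space with a $\delta_i$-Ahlfors regular measure $\mu_i$; that is, $\mu_i(B(x,r))\asymp r^{\delta_i}$ for $x\in X_i$ and $0<r\le1$. We give $X:=\prod_iX_i$ the maximum metric and the product measure $\mu$, and put $\delta:=\sum_i\delta_i$. Balls are open unless stated otherwise. As usual, $\ll$, $\gg$ and $\asymp$ denote inequalities up to constant factors.

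For $F\subset X$, let $\cH^f_\eta(F)$ be the infimum of $\sum_kf(r_k)$ over all countable covers of $F$ by balls of radii $r_k\le\eta$. Then $\cH^f_\infty$ is the \emph{Hausdorff content} and $\cH^f:=\lim_{\eta\to0}\cH^f_\eta$ is the \emph{Hausdorff measure}. For admissible $f$, using diameters instead of radii changes these only by bounded factors. We use two standard facts.
\begin{itemize}
\item \emph{Mass distribution principle.} If $\nu(B(x,r))\ll f(r)$ for all balls, then $\cH^f_\infty(F)\gg\nu(F)$.
\item \emph{Covering lemma} \cite[Theorem 1.2]{Hei}. A family of balls of bounded radii has a disjoint subfamily such that every ball of the family meets a selected ball of at least half its radius. The fivefold enlargements of the selected balls therefore cover the family.
\end{itemize}

The principle of Beresnevich \& Velani \cite{BV} turns a full measure statement for enlarged balls into a Hausdorff measure statement for the original balls. Its analogues for rectangles in \cite{WW,He1,LLVWZ} likewise start from full measure or from ubiquity. We start instead from the following form of Falconer's large intersection property \cite{Fa}. For $\delta$-admissible $f$, let $\cG^f$ be the class of $G_\delta$ sets $F\subset X$ for which there is $c>0$ with
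\begin{equation}\label{G}
\cH^f_\infty(F\cap B)\ge c\,\mu(B)\qquad\text{for all balls }B.
\end{equation}
We write $\cG^t$ when $f(r)=r^t$. By the mass distribution principle, a $G_\delta$ set of full measure lies in every $\cG^f$. The next statement is \cite[Theorem 2.4 and Corollary 2.6]{He1}. The class is defined there with $\cH^f_\infty(B)$ in place of $\mu(B)$, and the cited corollary shows that the two definitions agree.

\begin{thmHb}
Let $f$ be $\delta$-admissible. If $U_1\supset U_2\supset\cdots$ are open sets satisfying \eqref{G} with a common $c$, then $\bigcap_KU_K\in\cG^f$. The class $\cG^f$ is closed under countable intersections, and $\cH^f(F)=\cH^f(X)$ for every $F\in\cG^f$.
\end{thmHb}

\subsection{Transference for rectangles without full measure}

For $x\in X$ and $\va\in(0,\infty)^p$, put
\[
R(x,\va):=\prod_{i=1}^pB(x_i,a_i),\qquad N(\va,r):=\prod_{i=1}^p\max\{1,a_i/r\}^{\delta_i}.
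\]
Suppose that all $a_i\le2$ and $r\le1$. By Ahlfors regularity, $R(x,\va)$ can be covered by $\ll N(\va,r)$ balls of radius $r$, and any such ball contains a proportion $\ll1/N(\va,r)$ of its measure.

A \emph{shape sequence} is a sequence of pairs $(\va_n,\vb_n)$ such that
\[
0<b_{i,n}\le a_{i,n},\qquad 1\ge a_{1,n}\ge\dots\ge a_{p,n},
\]
and each $a_{i,n}$ is non-increasing in $n$ and tends to zero. Thus the large shapes are nested, as they are in \cite{WW,LLVWZ}, while the small shapes are unrestricted. Given $0<t\le\delta$, we share out $t$ among the factors, longest side first:
\[
\theta_i=\theta_i(t):=\min\{\delta_i,\ (t-\delta_1-\dots-\delta_{i-1})^+\}.
\]
Note that $\sum_i\theta_i=t$.

\begin{theorem}\label{thm:mtp}
Let $0<t\le\delta$, let $f$ be $\delta$-admissible and let $(\va_n,\vb_n)$ be a shape sequence. Consider the condition
\begin{equation}\label{T}
\prod_{i=1}^p\max\{r,a_{i,n}\}^{\theta_i}\le C\,f(r)\,N(\vb_n,r)\qquad\text{for all }n\in\N,\ 0<r\le1.
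\end{equation}
\begin{itemize}
\item[(i)] If \eqref{T} holds for some $C$, then for any centres $x_n\in X$,
\[
\limsup_{n\to\infty}R(x_n,\va_n)\in\cG^t\quad\Longrightarrow\quad\limsup_{n\to\infty}R(x_n,\vb_n)\in\cG^f .
\]
In particular, the second set then has $\cH^f$-measure $\cH^f(X)$.
\item[(ii)] If \eqref{T} holds for no $C$, then there are centres $x_k$ and indices $n_1\le n_2\le\cdots$ tending to infinity such that
\[
\limsup_{k\to\infty}R(x_k,\va_{n_k})\in\cG^t\qquad\text{and}\qquad\cH^f\Big(\limsup_{k\to\infty}R(x_k,\vb_{n_k})\Big)=0 .
\]
\end{itemize}
\end{theorem}

We now specialise to the setting of \cite{LLVWZ}. Let $\vu\in(0,\infty)^p$ and $\vv\in(0,\infty]^p$ satisfy $u_i\le v_i$, and label the factors so that $u_1\le\dots\le u_p$. Define the \emph{dimensional number}
\begin{equation}\label{st}
s_t(\vu,\vv):=\inf_{\alpha>0}s_t(\vu,\vv;\alpha),\qquad
s_t(\vu,\vv;\alpha):=\frac1\alpha\sum_{i=1}^p\Big(\theta_i\min\{u_i,\alpha\}+\delta_i(\alpha-v_i)^+\Big).
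\end{equation}

\begin{theorem}\label{thm:dim}
Let $0<t\le\delta$ and $x_n\in X$. Let $r_n$ and $v_{i,n}$ be positive numbers with $r_n\to0$ and $v_{i,n}\to v_i$. Suppose that
\[
\limsup_{n\to\infty}\prod_{i=1}^pB(x_{i,n},r_n^{u_i})\in\cG^{t'}\qquad\text{for all }0<t'<t.
\]
Then $F:=\limsup_{n}\prod_iB(x_{i,n},r_n^{v_{i,n}})$ belongs to $\cG^s$ for all $0<s<s_t(\vu,\vv)$, and
\[
\dimH F\ge s_t(\vu,\vv).
\]
For every $X$, $t$, $\vu$ and $\vv$, there is such a configuration for which equality holds.
\end{theorem}

\begin{remark}
By Lemma~\ref{lem:number} below, $s_\delta(\vu,\vv)$ is the number $s_0(\vu,\vv)$ of \cite{LLVWZ}. In that paper the $X_i$ are locally compact subsets of Euclidean spaces carrying Ahlfors regular probability measures. Such a set is bounded and open in its closure, and the measure is Ahlfors regular on the closure. So $X$ is an open set of full measure in the compact space $\overline X$, and it lies in every class $\cG^s$ of that space. We may therefore apply Theorem~\ref{thm:dim} in $\overline X$ with $t=\delta$, and intersect with $X$ by Theorem~H2. This recovers \cite[Theorem 2.1]{LLVWZ}.
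\end{remark}

\begin{remark}
An example in \cite{LLVWZ} shows that the limits $v_i$ alone cannot determine Hausdorff measure. This is consistent with Theorem~\ref{thm:mtp}, since \eqref{T} involves the actual radii.
\end{remark}

\subsection{Proof of Theorem \ref{thm:main} modulo Theorem \ref{thm:mtp}}

We identify $\I^d$ with the torus $\T^d$ when convenient. We write $m$ for the Haar probability measure on a torus of any dimension, including the one-point torus $\T^0$. For $Q\subset\N$ and $1\le j\le d+1$, let
\begin{gather*}
A_j(q):=\{(x_j,\dots,x_d)\in\T^{d-j+1}:\ \|qx_i\|\le\psi_i(q)\ \ (j\le i\le d)\},\\
U_j(Q):=\bigcup_{q\in Q}A_j(q),\qquad W(\Psi;Q):=\limsup_{q\in Q}A_1(q).
\end{gather*}
Call $Q$ \emph{ordered} if $\psi_1(q)\le\dots\le\psi_d(q)$ for all $q\in Q$. Up to permutations of the coordinates, $W_d(\Psi)$ is the union of the $d!$ sets $W(\Psi;Q)$ attached to the ordered sets in the definition of $\Sigma(\Psi)$. So Proposition~\ref{prop:leb} below gives the Lebesgue part of Theorem~\ref{thm:main}. We then apply that part to $\Psi^f$, and Propositions~\ref{prop:upper} and~\ref{prop:lower} give the rest. Implied constants in this subsection depend only on $d$.

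\subsubsection{The Lebesgue measure}

For $x\in\T$, let $\Delta_n(x)$ be the distance from $x$ to the set of reduced fractions with denominator $n$. The following is \cite[Theorem 2]{KMY} with $\varepsilon=1$.

\begin{thmK}
Let $\cN\subset\N$ be finite, let $\eta_n\in[0,1/(2n)]$ for $n\in\cN$, and put $S:=\sum_{n\in\cN}2\varphi(n)\eta_n$. Then, with an absolute implied constant,
\[
\int_\T\big(\#\{n\in\cN:\Delta_n(x)<\eta_n\}\big)^2dx\ll S+S^2 .
\]
\end{thmK}

We need a version for bump functions.

\begin{lemma}\label{lem:bump}
For $n$ in a finite set $\cN\subset\N$, let $h_n:[0,\infty)\to[0,1]$ be non-increasing, right-continuous and zero on $[1/(2n),\infty)$. Put $M:=\sum_{n\in\cN}\int_\T h_n(\Delta_n(x))\,dx$. Then
\[
\int_\T\Big(\sum_{n\in\cN}h_n(\Delta_n(x))\Big)^2dx\ll M+M^2 .
\]
\end{lemma}

\begin{proof}
Take independent random variables $\eta_n\in[0,1/(2n)]$ with $\mathbb P(\eta_n>\eta)=h_n(\eta)$ for all $\eta\ge0$. The sum in the integrand is the expectation of $\#\{n\in\cN:\Delta_n(x)<\eta_n\}$. By Jensen's inequality and Theorem~KMY, the integral is $\ll\mathbb E(S+S^2)$. Now $\mathbb ES=M$. The summands of $S$ are independent and lie in $[0,1]$, so $\mathbb ES^2\le M+M^2$.
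\end{proof}

The next lemma will control all the coordinates except the thinnest.

\begin{lemma}\label{lem:per}
Let $F,F'\subset\T^k$ be measurable and invariant under translation by $\frac1n\Z^k$ and $\frac1{n'}\Z^k$ respectively. Let $L:=\operatorname{lcm}(n,n')$. If $F$ is a union of rectangles all of whose sides have length at least $1/L$, then
\[
m(F\cap F')\le2^k\,m(F)\,m(F').
\]
\end{lemma}

\begin{proof}
Fix $y\in\T^k$. The $L^k$ cubes of side $1/L$ centred at the points of $y+\frac1L\Z^k$ tile the torus. If the centre of such a cube lies in $F$, then the cube meets $F$ in measure at least $(2L)^{-k}$. So the average of $1_F$ over $y+\frac1L\Z^k$ is at most $2^km(F)$. Since $\frac1n\Z^k+\frac1{n'}\Z^k=\frac1L\Z^k$, the invariance of $F$ shows that this is also the average of $1_F$ over $y+\frac1{n'}\Z^k$. By the invariance of $F'$, the integral of the latter average over $y\in F'$ is $m(F\cap F')$.
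\end{proof}

\begin{proposition}\label{prop:leb}
Let $Q$ be ordered. Then
\begin{equation}\label{union}
m(U_j(Q))\asymp\min\{1,\Sigma_j(Q)\}\qquad(1\le j\le d+1).
\end{equation}
Moreover, $m(W(\Psi;Q))=0$ if $\Sigma_1(Q)<\infty$, and $m(W(\Psi;Q))=1$ otherwise.
\end{proposition}

\begin{proof}
For $j=d+1$, the two sides of \eqref{union} are equal. Let $j\le d$, and assume \eqref{union} for $j+1$ and all ordered sets.

\medskip\noindent\emph{Step 1: reducing the $j$-th coordinate.} Write the points of $\T^{d-j+1}$ as $(x,y)$ with $x\in\T$, and let
\begin{equation}\label{En}
E_n:=\bigcup_{q\in Q,\ n\mid q}\{x:\Delta_n(x)\le\ell_j(q)\}\times A_{j+1}(q).
\end{equation}
Writing each fraction with denominator $q$ in lowest terms, we see that $U_j(Q)=\bigcup_nE_n$. Put
\[
F_n(\eta):=U_{j+1}(Q_j(n,\eta)),\qquad h_n(\eta):=m(F_n(\eta)).
\]
For all but countably many $x$, the fibre of $E_n$ over $x$ is $F_n(\Delta_n(x))$. The function $h_n$ is non-increasing. It is right-continuous because $Q_j(n,\eta)$ is defined by a strict inequality. It vanishes for $\eta\ge1/(2n)$ because $\ell_j(q)\le1/(2q)$. Hence
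\[
m(E_n)=\int_\T h_n(\Delta_n(x))\,dx=2\varphi(n)\int_0^\infty h_n(\eta)\,d\eta .
\]
Subsets of $Q$ are ordered, so the induction hypothesis gives
\begin{equation}\label{sumEn}
\sum_nm(E_n)\asymp\Sigma_j(Q).
\end{equation}

\noindent\emph{Step 2: overlaps.} Let $n\ne n'$ and $L:=\operatorname{lcm}(n,n')$. Fix $x$, and put $\eta:=\Delta_n(x)$ and $\eta':=\Delta_{n'}(x)$. Reduced fractions with denominators $n$ and $n'$ are at least $1/L$ apart in $\T$. So $\eta+\eta'\ge1/L$, and by symmetry we may assume that $2\eta\ge1/L$. As $Q$ is ordered, $F_n(\eta)$ is a union of rectangles whose sides have lengths
\[
2\ell_i(q)\ge2\ell_j(q)>2\eta\ge1/L\qquad(i>j).
\]
Also $F_n(\eta)$ is invariant under $\frac1n\Z^{d-j}$, and $F_{n'}(\eta')$ under $\frac1{n'}\Z^{d-j}$. Applying Lemma~\ref{lem:per}, which is trivial if $j=d$, and integrating over $x$, we obtain
\[
m(E_n\cap E_{n'})\le2^d\int_\T h_n(\Delta_n(x))\,h_{n'}(\Delta_{n'}(x))\,dx .
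\]
Let $\cN$ be finite and $M:=\sum_{n\in\cN}m(E_n)$. Lemma~\ref{lem:bump} now gives $\sum_{n,n'\in\cN}m(E_n\cap E_{n'})\ll M+M^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
m\Big(\bigcup_{n\in\cN}E_n\Big)\gg\min\{1,M\}.
\end{equation}
Together with \eqref{sumEn} and the trivial upper bound, this proves \eqref{union}.

\medskip\noindent\emph{Step 3: the $\limsup$ set.} Take $j=1$. Then
\begin{equation}\label{incl}
\limsup_nE_n\ \subset\ W(\Psi;Q)\ \subset\ \limsup_nE_n\ \cup\ \{x_1\in\mathbb Q\}.
\end{equation}
The first inclusion holds because $q\ge n$ in \eqref{En}. For the second, suppose that infinitely many $q$ lead to the same $n$. Then $\Delta_n(x_1)=0$, as $\ell_1(q)\to0$.

If $\Sigma_1(Q)<\infty$, then $W(\Psi;Q)$ is null by \eqref{sumEn} and the Borel--Cantelli lemma. Otherwise \eqref{CS} gives $m(\bigcup_{n\ge K}E_n)\gg1$ for all $K$, so $W(\Psi;Q)$ has positive measure.

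To conclude, we use the cross fibering argument of \cite{BHV}. By Cassels' zero-one law \cite{Cas}, the set $\{x\in\T:\|qx\|\le\psi(q)\text{ infinitely often}\}$ has measure $0$ or $1$ for every $\psi\ge0$. Each section of $W(\Psi;Q)$ parallel to a coordinate axis is of this form, up to a countable set. So the indicator function of $W(\Psi;Q)$ is unchanged almost everywhere by averaging over any one coordinate. Averaging over all of them in turn shows that it is almost everywhere constant.
\end{proof}

\subsubsection{The convergence case}

We begin with a weighted form of Gallagher's theorem \cite{Ga}.

\begin{lemma}\label{lem:gal}
Let $d\ge2$, and let $Q$ be ordered with $\psi_1=\psi_2$ on $Q$. If $\sum_{q\in Q}\psi_1(q)\cdots\psi_d(q)=\infty$, then $m(W(\Psi;Q))>0$.
\end{lemma}

\begin{proof}
Let $A^*(q)$ be the union of those rectangles of $A_1(q)$ whose centres $\mathbf p/q$ satisfy $\gcd(p_1,p_2,q)=1$. These make up a proportion at least $6/\pi^2$, so
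\[
m(A^*(q))\asymp m(A_1(q))=2^d\psi_1(q)\cdots\psi_d(q).
\]
Suppose that $A^*(q)$ meets $A^*(q')$, where $q\ne q'$ are in $Q$. The point $(p_1/q,p_2/q)$ has order $q$ in $\T^2$, so the two centres concerned differ in one of the first two coordinates. Hence $\ell_1(q)+\ell_1(q')\ge1/\operatorname{lcm}(q,q')$. Lemma~\ref{lem:per} therefore applies to $A_1(q)$ and $A_1(q')$, in one order or the other, and gives
\[
m(A^*(q)\cap A^*(q'))\ll m(A^*(q))\,m(A^*(q')).
\]
By the Cauchy--Schwarz inequality, every tail of $\bigcup_{q\in Q}A^*(q)$ has measure $\gg1$.
\end{proof}

The function minimised in \eqref{kappa} is non-increasing for $r\le\min_i\ell_i(q)$ and non-decreasing for $r\ge\max_i\ell_i(q)$. So we may fix a minimiser $\sigma_q$ between these two values. Since $f(\sigma_q)\ge\sigma_q^d$, the product $\prod_i\max\{\ell_i(q),\sigma_q\}$ is at most $\kappa_f(q)$. It is also at most $(2q)^{-d}$. Comparison with \eqref{rho} gives
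\begin{equation}\label{sigma}
\min_i\ell_i(q)\le\sigma_q\le\rho_q\le1/(2q).
\end{equation}
Covering $A_1(q)$ by cubes of radius $\sigma_q$ costs $\ll q^d\kappa_f(q)$. Hence, for any $Q$,
\begin{equation}\label{easy}
\sum_{q\in Q}q^d\kappa_f(q)<\infty\quad\Longrightarrow\quad\cH^f(W(\Psi;Q))=0 .
\end{equation}

\begin{proposition}\label{prop:upper}
Let $Q$ be ordered. If $m(W(\Psi^f;Q))=0$, then $\cH^f(W(\Psi;Q))=0$.
\end{proposition}

\begin{proof}
The set $Q$ is also ordered for $\Psi^f$. If $\rho_q=1/(2q)$, then $\psi_i^f(q)=1/2$ for all $i$. This can happen for only finitely many $q\in Q$, and we discard them. Then $\prod_i\psi_i^f(q)=q^d\kappa_f(q)$ on $Q$. Let
\[
Q':=\{q\in Q:\rho_q\ge\ell_2(q)\},\qquad Q'':=Q\setminus Q',
\]
with $Q':=\emptyset$ if $d=1$.

\medskip\noindent\emph{Case 1: the set $Q'$.} Here $\psi_1^f=\psi_2^f$. Lemma~\ref{lem:gal}, applied to $\Psi^f$, shows that $\sum_{q\in Q'}q^d\kappa_f(q)<\infty$. So $\cH^f(W(\Psi;Q'))=0$ by \eqref{easy}.

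\medskip\noindent\emph{Case 2: the set $Q''$.} We may assume that $Q''$ is infinite. For $q\in Q''$ and $i\ge2$ we have $\ell_1(q)\le\sigma_q\le\rho_q<\ell_i(q)$. So only the first side is enlarged, and \eqref{rho} reduces to
\begin{equation}\label{key}
f(\sigma_q)=\rho_q\,\sigma_q^{d-1}.
\end{equation}
In particular $f(\sigma_q)/\sigma_q^{d-1}\to0$ along $Q''$, so hyperplanes are $\cH^f$-null.

Let $E_n$ and $E_n^f$ be the sets \eqref{En} formed with $j=1$ and $Q''$, from $\Psi$ and from $\Psi^f$ respectively. By Proposition~\ref{prop:leb} and \eqref{sumEn}, $\sum_nm(E_n^f)<\infty$. In view of \eqref{incl}, it suffices to cover each $E_n$ by cubes of radius $\ll1/n$ at a total cost $\ll m(E^f_n)$.

Fix $n$. For each $q\in Q''$ divisible by $n$, take all closed cubes of radius $\sigma_q$ contained in $A_2(q)$. Their union is $A_2(q)$. Apply the covering lemma to all these cubes together. This gives disjoint cubes $C_k\subset A_2(q_k)$ with centres $y_k$ and radii $\sigma_{q_k}$. (If $d=1$, take a single $q_k$ for which $\sigma_{q_k}$ is largest.)

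Let $(x,y)\in E_n$. For some $q$, we have $\Delta_n(x)\le\ell_1(q)\le\sigma_q$, and $y$ lies in one of our cubes of radius $\sigma_q$. This cube meets some $C_k$ with $\sigma_q\le2\sigma_{q_k}$. Hence $E_n$ is covered by the cubes of radius $6\sigma_{q_k}$ centred at the points $(a/n,y_k)$ with $\gcd(a,n)=1$. By \eqref{key}, the cost of this cover is
\[
\ll\varphi(n)\sum_kf(\sigma_{q_k})=\varphi(n)\sum_k\rho_{q_k}\sigma_{q_k}^{d-1}\le\sum_km\big(\{x:\Delta_n(x)\le\rho_{q_k}\}\times C_k\big).
\]
The sets in the last sum are disjoint subsets of $E_n^f$, so the sum is at most $m(E_n^f)$.
\end{proof}

\subsubsection{The divergence case modulo Theorem \ref{thm:mtp}}

\begin{proposition}\label{prop:lower}
If $W_d(\Psi^f)$ has full Lebesgue measure, then $\cH^f(W_d(\Psi))=\cH^f(\I^d)$.
\end{proposition}

\begin{proof}
We apply Theorem~\ref{thm:mtp}(i) with $X_i=\I$ and $t=\delta=d$. Fix $q$, and abbreviate $\ell_i=\ell_i(q)$ and $\rho=\rho_q$. For $\mathbf p\in\{0,\dots,q\}^d$, the closed rectangle with centre $\mathbf p/q$ and radii $\max\{\ell_i,\rho\}$ is a finite union of closed cubes of radius $\rho$ whose centres $z$ satisfy $|z_i-p_i/q|\le(\ell_i-\rho)^+$. To each such $z$ in $\I^d$, attach the radii
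\[
a_i:=2\rho,\qquad b_i:=\min\{\ell_i,\rho\}.
\]
Do this for all $q$ and $\mathbf p$, and list the results in order of non-increasing $\rho$. This gives a shape sequence.

The $\limsup$ of the cubes $R(z,\va)$ contains every point of $W_d(\Psi^f)$ in the open unit cube, so it belongs to $\cG^d$. Each $R(z,\vb)$ lies in the rectangle with centre $\mathbf p/q$ and radii $\ell_i$, so the $\limsup$ of these sets lies in $W_d(\Psi)$.

It remains to check \eqref{T}, whose left side is $\max\{r,2\rho\}^d$. First, $f(r)N(\vb,r)\ge r^d$. Second, $\max\{1,\ell_i/r\}\le\max\{1,b_i/r\}\max\{1,\ell_i/\rho\}$, so \eqref{kappa} and \eqref{rho} give
\[
f(r)N(\vb,r)\ge\frac{\kappa_f(q)}{\prod_i\max\{1,\ell_i/\rho\}}\ge\rho^d .
\]
Thus \eqref{T} holds with $C=2^d$.
\end{proof}

\subsection{Proof of Corollaries \ref{cor:dim} \& \ref{cor:simple}}

In \eqref{En} with $j=1$ and $n\in Q$, the term $q=n$ alone has measure $2^d(\varphi(n)/n)\prod_i\psi_i(n)$. Applying this to $\Psi^f$, we obtain from \eqref{sumEn} that
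\[
\Sigma(\Psi^f)\gg\sum_q\frac{\varphi(q)}q\min\{q^d\kappa_f(q),2^{-d}\}.
\]
If the minimum equals $2^{-d}$ infinitely often, then $W_d(\Psi^f)=\I^d$. So in all cases
\begin{equation}\label{phi}
\sum_q\varphi(q)q^{d-1}\kappa_f(q)=\infty\quad\Longrightarrow\quad\cH^f(W_d(\Psi))=\cH^f(\I^d).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
The upper bound follows from \eqref{easy}. Suppose that $\sum_qq^d\kappa_s(q)=\infty$, and let $0<s'<s$. The minimisers in \eqref{kappa} are at most $1/q$, so $\kappa_{s'}(q)\ge q^{s-s'}\kappa_s(q)$. Since $\varphi(q)\gg_\varepsilon q^{1-\varepsilon}$, \eqref{phi} applies with $f(r)=r^{s'}$. Hence $\dimH W_d(\Psi)\ge s'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
The convergence half of \eqref{simple} is \eqref{easy}.

(i) Here $\kappa_f$ is non-increasing. Since $\sum_{2^k\le q<2^{k+1}}\varphi(q)\gg4^k$, the series in \eqref{phi} diverges whenever $\sum_qq^d\kappa_f(q)$ does.

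(ii) Put $\gamma(r):=f(r)/r^{d-1}$. Suppose first that $\liminf_{r\to0}\gamma(r)>0$. If $\Sigma(\Psi^f)<\infty$, then the proof of Proposition~\ref{prop:upper} applies to each of the $d!$ ordered sets. By \eqref{key}, $Q''$ is finite, and so Case~1 gives $\sum_qq^d\kappa_f(q)<\infty$. Thus divergence of this series forces $\Sigma(\Psi^f)=\infty$, and Theorem~\ref{thm:main} applies.

Now suppose that $\liminf_{r\to0}\gamma(r)=0$. We adapt the example of \cite{DS}. For $k\ge2$, choose $P_k\in\N$ with $\sum_{e\mid P_k}1/e\ge k^2$, and a multiple $D_k$ of $P_k$ with $D_k/P_k>D_{k-1}$, where $D_1:=1$. Let $r_k$ be the largest $r\le1$ with $\gamma(r)=1/(k^2D_k)$. Then $\gamma\ge\gamma(r_k)$ on $[r_k,1]$, and $r_k\le\gamma(r_k)\le1/(2D_k)$. For $q=D_k/e$ with $e\mid P_k$, put
\[
\psi_1(q):=qr_k,\qquad\psi_2(q)=\dots=\psi_d(q):=1/2 .
\]
For all other $q$, take the $\psi_i(q)$ so small that $q^d\kappa_f(q)\le q^{-2}$. By \eqref{easy}, these other $q$ contribute an $\cH^f$-null set.

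For $q$ in the $k$-th block, $\kappa_f(q)=\gamma(r_k)(2q)^{1-d}$. So this block contributes at least $2^{1-d}$ to $\sum_qq^d\kappa_f(q)$, and the series diverges. On the other hand, all the sets $A_1(q)$ of the block lie in $\{\|D_kx_1\|\le D_kr_k\}$. Covering this set by cubes of radius $r_k$ costs $\ll D_k\gamma(r_k)=k^{-2}$. Hence $\cH^f(W_d(\Psi))=0$.
\end{proof}

\section{The dimensional number and the lower bound in Theorem \ref{thm:dim}}

\begin{lemma}\label{lem:number}
Let $\mathcal L:=\{i:v_i<\infty\}$.
\begin{itemize}
\item[(i)] $s_t(\vu,\vv)=\min\big\{\min_{i\in\mathcal L}s_t(\vu,\vv;v_i),\ \sum_{i\in\mathcal L}\delta_i\big\}\le t$.
\item[(ii)] If $0<t'<t$, then $s_{t'}(\vu,\vv)\ge s_t(\vu,\vv)-(t-t')$.
\item[(iii)] If $\vv(n)\to\vv$, then $\liminf_ns_t(\vu,\vv(n))\ge s_t(\vu,\vv)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $c$ be the stated minimum. Since $s_t(\vu,\vv;\alpha)\to\sum_{i\in\mathcal L}\delta_i$ as $\alpha\to\infty$, we have $s_t(\vu,\vv)\le c$. The function $G(\alpha):=\alpha\,s_t(\vu,\vv;\alpha)-c\alpha$ is non-negative at $0$ and at each finite $v_i$. It is concave between consecutive such points and non-decreasing beyond the last. So $G\ge0$, which gives equality. Finally, $s_t(\vu,\vv;u_1)=t$.

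(ii) Each $\theta_i$ is non-decreasing in $t$, their sum is $t$, and $\min\{u_i,\alpha\}/\alpha\le1$.

(iii) For $i\in\mathcal L$ and all $\alpha>0$,
\[
\frac{(\alpha-v_{i,n})^+}{\alpha}\ge\frac{(\alpha-v_i)^+}{\alpha}-\frac{|v_{i,n}-v_i|}{v_i}.
\]
For $i\notin\mathcal L$ we simply use $(\alpha-v_{i,n})^+\ge0=(\alpha-v_i)^+$.
\end{proof}

When $t=\delta$ we have $\theta_i=\delta_i$. The $k$-th term of $s_\delta(\vu,\vv;v_i)$ is then $\delta_k$ if $u_k>v_i$, is $\delta_k(1-(v_k-u_k)/v_i)$ if $v_k\le v_i$, and is $\delta_ku_k/v_i$ otherwise. So part (i) identifies $s_\delta(\vu,\vv)$ with the dimensional number of \cite{LLVWZ}.

The link with \eqref{T} is the following identity. If $a_i=\rho^{u_i}$, $b_i=\rho^{v_i}$ and $r=\rho^\alpha$ with $0<\rho<1$ and $\alpha>0$, then
\begin{equation}\label{link}
\frac{\prod_i\max\{r,a_i\}^{\theta_i}}{N(\vb,r)}=r^{s_t(\vu,\vv;\alpha)}.
\end{equation}

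\begin{proof}[Proof of the lower bound in Theorem \ref{thm:dim} modulo Theorem \ref{thm:mtp}]
Replacing $v_{i,n}$ by $\max\{v_{i,n},u_i\}$ can only shrink $F$, and does not change the limits. Fix $0<s<s_t(\vu,\vv)$. By Lemma~\ref{lem:number}, there is $t'<t$ such that $s_{t'}(\vu,\vv(n))\ge s$ for all large $n$, where $\vv(n):=(v_{1,n},\dots,v_{p,n})$. After discarding finitely many $n$ and reordering, we may assume that this holds for all $n$, and that $1>r_1\ge r_2\ge\cdots$. The radii $r_n^{u_i}$ and $r_n^{v_{i,n}}$ then form a shape sequence. By \eqref{link}, it satisfies \eqref{T} with $t'$ in place of $t$, $f(r)=r^s$ and $C=1$. So $F\in\cG^s$, and in particular $\dimH F\ge s$.
\end{proof}

\section{Proof of Theorem \ref{thm:mtp}(i)}

We compare the contents of finite or countable unions of large and small rectangles directly. Theorem~H2 then takes the place of a Cantor construction. Implied constants in this section depend only on $X$, $\mu$ and $C$.

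\subsection{Preliminaries}

Let $j$ be the largest index with $\theta_j>0$. For $i>j$, replace $a_{i,n}$ by $a_{j,n}$. We still have a shape sequence, condition \eqref{T} is unchanged, and the large rectangles can only grow. So we may assume that $a_{j,n}=\dots=a_{p,n}$. Since $\theta_i=\delta_i$ for $i<j$, condition \eqref{T} now reads
\begin{equation}\label{T2}
\bar r_n^{\,t}\,N(\va_n,\bar r_n)\le C\,f(r)\,N(\vb_n,r),\qquad\text{where }\bar r_n:=\max\{r,a_{p,n}\}.
\end{equation}
Write $\widetilde R_n:=R(x_n,\va_n)$, $R_n:=R(x_n,\vb_n)$ and $\lambda\widetilde R_n:=R(x_n,\lambda\va_n)$.

\subsection{An inequality between contents}

\begin{proposition}\label{prop:content}
For every $I\subset\N$,
\[
\cH^t_\infty\Big(\bigcup_{n\in I}\widetilde R_n\Big)\ll\cH^f_\infty\Big(\bigcup_{n\in I}R_n\Big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: separation.} Run through $I$ in increasing order. Retain $n$ if $2\widetilde R_n$ is disjoint from the doubles of all rectangles retained earlier. As the radii are non-increasing, every $\widetilde R_{n'}$ with $n'\in I$ lies in $5\widetilde R_n$ for some retained $n$. Relabel the retained indices as $1,2,\dots$, keeping their order.

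\medskip\noindent\emph{Step 2: choosing masses.} We assign masses $w_1,w_2,\dots\ge0$ greedily, in the spirit of Frostman's lemma. Put
\[
\Lambda_k(x,r):=\sum_{n\le k:\ \widetilde R_n\cap B(x,r)\ne\emptyset}\frac{w_n}{N(\va_n,r)} .
\]
Given $w_1,\dots,w_{k-1}$, let $w_k$ be the largest number for which
\begin{equation}\label{load}
\Lambda_k(x,r)\le r^t\qquad\text{for all }x\in X,\ 0<r\le1.
\end{equation}
It exists because the permitted values $w_k\ge0$ form a closed bounded set containing $0$. Since $N(\va_n,1)=1$ and $X$ is covered by finitely many unit balls, $M:=\sum_nw_n\ll1$.

We claim that for each $k$, some ball $B(x,r)$ with $r\le1$ meets $\widetilde R_k$ and satisfies
\begin{equation}\label{heavy}
\Lambda_k(x,r)\ge r^t/2 .
\end{equation}
Indeed, $r^tN(\va_k,r)\ge\prod_ia_{i,k}^{\delta_i}$ for all $r\le1$. If the claim failed, we could therefore increase $w_k$ by $\frac12\prod_ia_{i,k}^{\delta_i}$ without violating \eqref{load}.

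\medskip\noindent\emph{Step 3: the large rectangles have content $\ll M$.} Let
\[
\omega:=\sum_nw_n\,\frac{\mu|_{10\widetilde R_n}}{\mu(10\widetilde R_n)},
\]
a measure of total mass $M$. Let $y\in5\widetilde R_k$, and let $B(x,r)$ be the ball in \eqref{heavy}. Suppose that $n\le k$ and that $\widetilde R_n$ meets $B(x,r)$. Then for each $i$,
\[
\operatorname{dist}(y_i,x_{i,n})<5a_{i,k}+(a_{i,k}+r)+(r+a_{i,n})\le9\max\{a_{i,n},r\}.
\]
So $B(y_i,10r)\cap B(x_{i,n},10a_{i,n})$ contains $B(y_i,r)$ if $r\le a_{i,n}$, and contains $B(x_{i,n},a_{i,n})$ otherwise. It follows that $B(y,10r)$ contains a proportion $\gg1/N(\va_n,r)$ of the measure of $10\widetilde R_n$. Hence
\[
\omega(B(y,10r))\gg\Lambda_k(x,r)\ge r^t/2 .
\]
Every point of $\bigcup_k5\widetilde R_k$ is thus the centre of a ball whose $\omega$-measure is $\gg$ the $t$-th power of its radius. The covering lemma gives $\cH^t_\infty(\bigcup_k5\widetilde R_k)\ll\omega(X)=M$.

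\medskip\noindent\emph{Step 4: the small rectangles have content $\gg M$.} Let
\[
\nu:=\sum_nw_n\,\frac{\mu|_{R_n}}{\mu(R_n)}.
\]
This measure gives mass $M$ to $\bigcup_nR_n$. Let $B=B(x,r)$. If $r>1$, then $\nu(B)\le M\ll f(r)$. If $r\le1$, then \eqref{T2} gives
\[
\nu(B)\ll\sum_{n:\ \widetilde R_n\cap B\ne\emptyset}\frac{w_n}{N(\vb_n,r)}\le C f(r)\sum_{n:\ \widetilde R_n\cap B\ne\emptyset}\frac{w_n}{\bar r_n^{\,t}N(\va_n,\bar r_n)} .
\]
By \eqref{load}, the terms of the last sum with $\bar r_n=r$ add up to at most $1$. For any other term, $r<a_{i,n}$ for all $i$, and so $x\in2\widetilde R_n$. By Step~1 there is at most one such term, and it is at most $\Lambda_n(x_n,\bar r_n)/\bar r_n^{\,t}\le1$. Thus $\nu(B)\ll f(r)$ for all balls. The mass distribution principle gives $\cH^f_\infty(\bigcup_nR_n)\gg M$. With Steps 1 and 3, this proves the proposition.
\end{proof}

\subsection{Passing to the $\limsup$ set}

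Suppose that $\widetilde F:=\limsup_n\widetilde R_n$ satisfies \eqref{G} for $\cH^t_\infty$ with constant $c$. Let $U_K:=\bigcup_{n\ge K}R_n$. Given a ball $B$, put $I:=\{n\ge K:\widetilde R_n\subset B\}$. Since the radii tend to zero, the sets $\widetilde R_n$ with $n\in I$ cover $\widetilde F\cap\frac12B$. By Proposition~\ref{prop:content},
\[
\cH^f_\infty(U_K\cap B)\gg\cH^t_\infty\big(\widetilde F\cap\tfrac12B\big)\gg c\,\mu(B),
\]
uniformly in $K$ and $B$. By Theorem~H2, $\limsup_nR_n=\bigcap_KU_K$ belongs to $\cG^f$. \qed

\section{Optimality of Theorems \ref{thm:mtp} \& \ref{thm:dim}}

Both optimality statements come from one construction.

\begin{lemma}\label{lem:sharp}
Let $(\va_k,\vb_k)$ be a shape sequence, and let $\varepsilon_k\in(0,1]$ tend to zero. Put $V_k:=\prod_i\max\{\varepsilon_k,a_{i,k}\}^{\theta_i}$. After passing to a subsequence, there are finite sets $Y_k\subset X$ such that
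\begin{itemize}
\item $\limsup_k\bigcup_{x\in Y_k}R(x,\va_k)\in\cG^t$;
\item $\bigcup_{x\in Y_k}R(x,\vb_k)$ is covered by $\ll N(\vb_k,\varepsilon_k)/V_k$ balls of radius $\varepsilon_k$.
\end{itemize}
\end{lemma}

\begin{proof}
We suppress the index $k$ where possible. Put $c_i:=\max\{\varepsilon,a_i\}$. Since $\prod_ic_i^{\delta_i}\le V\le1$, there is $\rho\in[c_p,1]$ such that the numbers $\hat c_i:=\max\{c_i,\rho\}$ satisfy $\prod_i\hat c_i^{\,\delta_i}=V$. We have $\rho^\delta\le V\le c_1^t\to0$. So along a subsequence the pairs $(\hat\vc,\vc)$ form a shape sequence.

Let $Z_k:=\prod_iZ_{i,k}$, where $Z_{i,k}$ is a maximal $\hat c_i$-separated subset of $X_i$. Then $\#Z_k\ll1/V$, and the rectangles $R(z,\hat\vc)$ with $z\in Z_k$ cover $X$. We claim that
\[
\prod_i\max\{r,\hat c_i\}^{\delta_i}\le r^tN(\vc,r)\qquad(0<r\le1).
\]
If $r\ge\rho$, the left side is $r^\delta N(\vc,r)$. If $r<\rho$, it is
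\[
V=\prod_ic_i^{\theta_i}\le r^t\prod_i\max\{1,c_i/r\}^{\theta_i}\le r^tN(\vc,r).
\]
This proves the claim. Theorem~\ref{thm:mtp}(i), with $\delta$ in place of $t$ and with $f(r)=r^t$, now shows that $\limsup_k\bigcup_{z\in Z_k}R(z,\vc)\in\cG^t$.

Cover each $R(z,\vc)$ by finitely many rectangles $R(x,\va)$, with $x_i=z_i$ if $a_i\ge\varepsilon$ and $x_i\in B(z_i,\varepsilon)$ otherwise. Let $Y_k$ be the set of all centres used. The first assertion follows. The rectangles $R(x,\vb)$ arising from a given $z$ all lie in $\prod_iB(z_i,2\max\{b_i,\varepsilon\})$. This set is covered by $\ll N(\vb,\varepsilon)$ balls of radius $\varepsilon$, which gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mtp}(ii)]
For each fixed $n$, condition \eqref{T} holds with some $C$, because $f(r)N(\vb_n,r)\ge\prod_ib_{i,n}^{\delta_i}$. So there is a subsequence of shapes, which we index by $k$, and there are $\varepsilon_k\in(0,1]$, such that
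\[
f(\varepsilon_k)N(\vb_k,\varepsilon_k)/V_k\le2^{-k}.
\]
In particular $f(\varepsilon_k)\le2^{-k}$, so $\varepsilon_k\to0$. Apply Lemma~\ref{lem:sharp}. The small rectangles of stage $k$ are covered at cost $\ll2^{-k}$, so their $\limsup$ is $\cH^f$-null.
\end{proof}

\begin{proof}[Proof that equality can hold in Theorem \ref{thm:dim}]
Choose $\alpha_k>0$ with $s_k:=s_t(\vu,\vv;\alpha_k)\to s_t(\vu,\vv)$. Choose $r_k<1$ decreasing to zero so quickly that $\varepsilon_k:=r_k^{\alpha_k}\le2^{-k}$. Let $v_{i,k}:=v_i$ if $v_i<\infty$, and $v_{i,k}:=u_i+\alpha_k+k$ otherwise. Apply Lemma~\ref{lem:sharp} with $a_{i,k}=r_k^{u_i}$ and $b_{i,k}=r_k^{v_{i,k}}$.

The $\limsup$ of the large rectangles lies in $\cG^t$, and hence in $\cG^{t'}$ for all $0<t'<t$. By \eqref{link}, the small rectangles of stage $k$ are covered by $\ll\varepsilon_k^{-s_k}$ balls of radius $\varepsilon_k$. Since $\sum_k\varepsilon_k^{s-s_k}<\infty$ for every $s>s_t(\vu,\vv)$, their $\limsup$ has dimension at most $s_t(\vu,\vv)$.
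\end{proof}

\end{document}
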